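\documentclass[11pt]{article}
\usepackage[textwidth=6.0in,textheight=9.0in,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{plain}[theorem]{}
\newcommand{\Sh}{\operatorname{Sh}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\RZ}{\operatorname{RZ}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\spe}{\operatorname{sp}}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\GSp}{\operatorname{GSp}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\n}{\mathfrak{n}}
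\newcommand{\XX}{\mathfrak{X}}
\newcommand{\YY}{\mathfrak{Y}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\MM}{\mathfrak{M}}
\newcommand{\cS}{\mathcal{S}}

\begin{document}

\title{Automorphic functions on the basic locus:\\ the $p$-adic construction of Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the basic locus of an arbitrary Shimura variety, at an arbitrary prime $p$, contains projective subvarieties whose dimension is given by the $\Q_p$-rank of the group $J$ attached to the basic class. When this rank is positive, every $p$-adic meromorphic function or automorphic form on the basic locus is algebraic, and so the basic locus determines the whole variety. In particular, for odd $p$ we obtain a group-theoretic construction of the canonical integral models of Shimura varieties of Hodge type.
\end{abstract}

\tableofcontents

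\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Over $\mathbb{C}$, a Shimura variety is built out of group theory: one writes down a double coset space, forms the graded ring of automorphic forms on it, and takes $\Proj$. The conjecture of Langlands and Rapoport (1987) proposes a group-theoretic description at a finite prime $p$, but only of a \emph{set}, that of the points with coordinates in $\F=\F_p^{\mathrm{al}}$. At the end of his article on the conjecture, Milne (2009, \S6) asks for a description of the \emph{variety}. His problem is to attach to the Shimura datum, by a natural construction, a scheme $L$ whose points are the set of Langlands and Rapoport, and then to identify $L$ with the reduction of the Shimura variety.

There is a $p$-adic counterpart of the double coset space, namely, the quotient of a Rapoport--Zink space by a $p$-arithmetic subgroup of a $p$-adic group $J$. In the situation of Cherednik and Drinfeld this quotient is the entire Shimura variety. In general it is only the \emph{basic locus}. At a prime of good reduction this is the tube around a subvariety of the special fibre of at most half its dimension; for the Siegel modular variety, it consists of the abelian varieties with supersingular reduction.

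In this article I show that the basic locus usually suffices. Let $(G,X)$ be any Shimura datum, let $p$ be any prime, and let $U_K$ be the basic locus in the $p$-adic analytic Shimura variety $\Sh_K$, of any level at $p$. Let $r$ be the smallest $\Q_p$-rank of a simple factor of $J^{\mathrm{ad}}$ on which the Hodge cocharacter is nontrivial. The results are the following.

\begin{description}
\item[A] (Theorem \ref{ci}) Through every finite set of points of $U_K$ there passes a projective subvariety of dimension $r$ that is contained in $U_K$. After the level has been raised, it can be taken to be a complete intersection of ample divisors in the minimal compactification $\Sh_K^*$.

\item[B] (Theorem \ref{main}) If $r\geq1$, then every meromorphic function on $U_K$ is a rational function on $\Sh_K$, every analytic section over $U_K$ of an algebraic vector bundle is algebraic, and
\[
\Sh_K^*\simeq\Proj\bigoplus\nolimits_{n\geq0}H^0(U_K,\omega^{n}),
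\]
where $\omega$ is the canonical bundle. For compact Shimura varieties there is a similar statement for coherent cohomology in degrees $<r$ (Theorem \ref{coh}).

\item[C] (Theorem \ref{L} and Proposition \ref{rzero}) Let $(G,X)$ be a Shimura $p$-datum of Hodge type, with $p$ odd. If $r\geq 1$, then the minimal compactification of the canonical integral model is $\Proj$ of the ring of invariant forms on the formal Rapoport--Zink space. For every $r$, the canonical integral model can be constructed from Rapoport--Zink spaces and the groups acting on them.
\end{description}

For the Siegel modular variety of genus $g$ we have $r=\lfloor g/2\rfloor$. Thus, for $g\geq2$, a Siegel modular form can be \emph{defined} as an invariant form on the Rapoport--Zink space, exactly as it is defined on the Siegel upper half space, and here too no growth condition is needed. In the situation of Cherednik and Drinfeld, $r$ is the dimension of the variety, and A says that every point is basic. For the modular curve, $r=0$ and B is false, since the basic locus is a union of discs. Statements A and B include the exceptional Shimura varieties and the ramified primes.

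I should say what is not proved. Statement C constructs a scheme $L$ and identifies it with the canonical model. The remaining part of Milne's problem, that $L(\F)$ is the set of Langlands and Rapoport, is then equivalent to their conjecture, and I prove no new case of that. For its status, see Kisin 2017 and Milne 2009, 2026. Nor do I prove that $U_K$ is uniformized by a local Shimura variety; A and B do not use this, and for C it is quoted.

The proof runs as follows. In the flag variety, the nonbasic points form a closed set of codimension at least $r+1$. In Section 2, I show that its image in the special fibre of every projective model still has codimension at least $r+1$. In Section 3, I approximate the Hodge--Tate period map, at a finite level, by a morphism on the special fibre of a model of the Shimura variety. A semiampleness theorem of Witaszek then yields a projective model of $\Sh^*_K$ in which the whole nonbasic locus, although it has interior points, specializes into a set of codimension at least $r+1$. A general complete intersection of dimension $r$ misses this set. In Section 4, B is deduced from the theory of formal functions along such a subvariety, and Section 5 contains the application to integral models.

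\subsection*{Some history}

The $p$-adic uniformization of entire Shimura varieties is due to Cherednik (1976) and Drinfeld (1976) for curves, and to Rapoport and Zink (1996) and Varshavsky (1998) in higher dimension. Rapoport and Zink also uniformized the basic locus in the PEL case. This was extended to Hodge type by Kim (2018) and by Howard and Pappas (2017); for abelian type, see Shen and Wu 2026. Serre (1996) and Ghitza (2004) showed that the systems of Hecke eigenvalues of modular forms modulo $p$ can be read off from the superspecial points. Statement C recovers the forms themselves.

Several ideas in the proof are borrowed. The construction of a model from approximations to the coordinates of the period map is that of Scholze (2015). He obtains ampleness from the affineness of the period map, for Hodge type; I use Witaszek's theorem in its place. The codimension of the nonbasic strata was used by Gleason and Louren\c{c}o (2022) to prove that $p$-adic period domains are connected. The passage from A to B rests on Hironaka and Matsumura 1968, and its archimedean ancestor is the pseudoconcavity argument of Andreotti and Grauert (1961). Finally, at a hyperspecial prime, the Hasse invariants of Boxer (2015) and of Goldring and Koskivirta (2019) exhibit unions of small Ekedahl--Oort strata as set-theoretic complete intersections. This is a counterpart of A in characteristic $p$, and it suggested the theorem.

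\subsection*{Notations and conventions}

We let $W=W(\F)$ and $B=W[1/p]$. We let $C$ be the completion of an algebraic closure of $B$, and we fix an isomorphism $\mathbb{C}\approx C$. The letter $k$ denotes a finite extension of $B$ in $C$, which may be enlarged in the course of an argument. A \emph{model} of a projective variety is a flat projective $\OO_k$-scheme with that generic fibre. A variety and its adic space are denoted by the same symbol, and $\spe$ denotes the specialization map to the special fibre of a model.

Throughout, $(G,X)$ is a Shimura datum with $d=\dim X>0$, and $\mu$ is its Hodge cocharacter. We let $\g$ be the Lie algebra of $G^{\mathrm{ad}}$ over $\Q_p$, and $2\rho$ the sum of the positive roots. Levels $K=K_pK^p$ are neat. The Shimura variety $\Sh_K$ and its minimal compactification $\Sh_K^*$ are taken over $C$ or, by means of the canonical model, over $k$. In \S\S1--4, $K'$ denotes an open normal subgroup of $K$ of the form $K'_pK^p$.

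\section{Preliminaries on the Hodge--Tate period map}

\subsection{The flag variety}

Let $\Fl$ be the flag variety of $G_C$ that receives the Hodge--Tate period map. It has dimension $d$. For a point $y$, let $\n_y$ be the nilradical of the corresponding parabolic subalgebra. The $\n_y$ form a vector bundle $\n$, dual to the tangent bundle, and so $\OO(1)\overset{\text{def}}{=}\det\n^\vee$ is very ample.

\begin{plain}\label{newton}
Let $y$ be a point of $\Fl$ with values in a complete algebraically closed field $C'\supset C$. It defines a modification $\mathcal{E}_y$ of the trivial $G^{\mathrm{ad}}$-bundle on the Fargues--Fontaine curve. To describe its adjoint bundle, choose a section of $\Q_p$-algebras $C'\to B^+\overset{\text{def}}{=}B^+_{\mathrm{dR}}(C')$, a uniformizer $t$ of $B^+$, and a gradation $\g_{C'}=\g_1\oplus\g_0\oplus\g_{-1}$ with $\g_1=\n_y$. Then $\ad\mathcal{E}_y$ is the modification of $\g\otimes\OO$ by the lattice
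\begin{equation}\label{lattice}
t^{-1}B^+\g_1\oplus B^+\g_0\oplus tB^+\g_{-1}.
\end{equation}
It has degree $0$, and $y$ is said to be \emph{basic} if it is semistable.

The class of $\mathcal{E}_y$ in Kottwitz's set $B(G^{\mathrm{ad}})$ defines a decomposition of the adic space $\Fl$ into finitely many Newton strata $\Fl^b$, a point being placed in the same stratum as its generalization of rank one. We use the following facts (Caraiani and Scholze 2017, \S\S3.5, 4.2; for general $G$, Chen, Fargues, and Shen 2021, \S5, and Shen 2023, \S2).
\begin{enumerate}
\item[(a)] The classes $b$ that occur all have the same Kottwitz invariant.
\item[(b)] The strata are stable under $G(\Q_p)$, and the set $Z$ of nonbasic points is closed.
\item[(c)] The maximal length of a chain of specializations in $\Fl^b$ is $d-\langle2\rho,\nu_b\rangle$, where $\nu_b$ is the dominant Newton point of $b$.
\end{enumerate}
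We let $J$ be the inner form of $G_{\Q_p}$ attached to the basic class defined by $\mu$. It is the group that acts on the basic Rapoport--Zink space.
\end{plain}

\subsection{The period map}

Choose a smooth projective toroidal compactification $\bar S_K$ of $\Sh_K$ whose boundary has normal crossings, and let $\bar S_{K'}$ be its normalization in $\Sh_{K'}$. We write $\omega$ for the logarithmic canonical bundle of $\bar S_K$ and for its inverse images. On $\bar S_{K'}$, it is the inverse image of an ample line bundle on $\Sh^*_{K'}$ (Mumford 1977, 3.4). Let $\bar S_\infty=\varprojlim\bar S_{K'}$, regarded as an object of the pro-Kummer-\'etale site, and let $\widehat\OO$ be the completed structure sheaf. The space $|\bar S_\infty|=\varprojlim|\bar S_{K'}|$ is quasi-compact.

\begin{plain}\label{HT}
The Hodge--Tate filtration on the adjoint local system defines a $K_p$-equivariant morphism
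\[
\pi\colon(\bar S_\infty,\widehat\OO)\to(\Fl,\OO)
\]
with the following properties (Rodr\'iguez Camargo 2022, Theorem 1.1.4; the construction rests on Diao, Lan, Liu, and Zhu 2023). We ignore Tate twists.
\begin{enumerate}
\item[(a)] There is an isomorphism $\pi^*\n^\vee\simeq\Omega^1(\log)\otimes\widehat\OO$. In particular, $\pi^*\OO(1)\simeq\omega\otimes\widehat\OO$.
\item[(b)] The geometric Sen operator of the tower, regarded as a map $\Omega^1(\log)^\vee\otimes\widehat\OO\to\g\otimes\widehat\OO$, has image $\pi^*\n$.
\end{enumerate}
These statements hold for every Shimura datum.

Concretely, let $V$ be a small affinoid in $\bar S_K$ with coordinates $T_1,\dots,T_d$ adapted to the boundary, and let $V_\infty$ be its inverse image in $\bar S_\infty$. Extracting all roots of the $T_i$ gives a covering $\tilde V\to V_\infty$ with a profinite Galois group $\Delta$. The space $\tilde V$ is affinoid perfectoid, and its ring of functions is the completed union of the rings at the finite stages. A section of $\widehat\OO$ on $V_\infty$ is a $\Delta$-invariant function on $\tilde V$, and $\pi$ gives a $\Delta$-invariant morphism $\tilde V\to\Fl$. As $|V_\infty|=|\tilde V|/\Delta$, we obtain a continuous map $\pi\colon|\bar S_\infty|\to|\Fl|$.
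\end{plain}

\begin{definition}
The \emph{basic locus} $U_K$ is the set of points of $\Sh_K$ whose lifts to $\bar S_\infty$ are mapped by $\pi$ to basic points. It is open, and $U_{K'}$ is the inverse image of $U_K$.
\end{definition}

For Shimura varieties of Hodge type, this is compared with the definition by reduction modulo $p$ in Lemma \ref{tube}.

\begin{lemma}\label{approx}
Let $f$ be a section of $\widehat\OO$ on $V_\infty$, let $x\in|V_\infty|$, and let $a\geq1$. There exist a level $K'$ and an analytic function $f'$, defined near the image of $x$ in $\bar S_{K'}$, such that $|f-f'|\leq|p^a|$ on a neighbourhood of $x$.
\end{lemma}

\begin{proof}
Let $H$ be the completion of the union of the residue fields of the images of $x$ at the finite levels, and lift $x$ to a point $\tilde x$ of $\tilde V$. The completed residue field of $\tilde x$ is the completion of a Galois extension of $H$, and every automorphism of this extension is induced by an element of $\Delta$. Therefore $f(\tilde x)$ is fixed by the Galois group, and so it lies in $H$ by the theorem of Ax, Sen, and Tate. Choose $f'$ at a finite level with $|f(\tilde x)-f'(\tilde x)|\leq|p^{a}|$. The inequality $|f-f'|\leq|p^a|$ defines an open subset of $\tilde V$ that is stable under $\Delta$ and contains $\tilde x$. Its image is the required neighbourhood.
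\end{proof}

\subsection{The boundary}

\begin{proposition}\label{boundary}
The period map sends the boundary of $\bar S_\infty$ into $Z$.
\end{proposition}

\begin{proof}
It suffices to consider a point $x$ of rank one, lying over the boundary divisor $T_1=0$, say. Let $y=\pi(x)$. The local monodromy around a boundary divisor of a toroidal compactification is generated by a nontrivial unipotent element of the arithmetic group. Its logarithm at $x$ is therefore a nonzero element $N$ of $\g$.

Let $\theta_1$ be the value on $T_1\partial/\partial T_1$ of the Sen operator of the adjoint local system. By construction, $\theta_1$ is the linear extension of the derivative of the action, on locally analytic sections, of the group $\Z_p(1)$ that permutes the $p$-power roots of $T_1$. This group fixes the points with $T_1=0$, and it acts on the fibre at such a point through the local monodromy. Hence $\theta_1(x)$ is a nonzero multiple of $\ad N$. Now (\ref{HT}b) shows that $N\in\n_y$.

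It follows that $t^{-1}N$ lies in the lattice (\ref{lattice}). The global section $N$ of $\g\otimes\OO$ therefore defines a nonzero map from a line bundle of degree $1$ to $\ad\mathcal{E}_y$, and so $\ad\mathcal{E}_y$ is not semistable.
\end{proof}

\section{The nonbasic part of the flag variety}

\subsection{Its codimension}

Write $G^{\mathrm{ad}}_{\Q_p}=\prod G_i$ with each $G_i$ simple over $\Q_p$, and correspondingly $J^{\mathrm{ad}}=\prod J_i$.

\begin{definition}
We let $r$ be the minimum of the $\Q_p$-ranks of those $J_i$ for which the component of $\mu$ in $G_i$ is nontrivial.
\end{definition}

Note that $r\leq d$, because a nontrivial flag variety of an absolutely simple group has dimension at least the rank of the group.

\begin{lemma}\label{rank}
If $\Fl^b$ is a nonbasic stratum, then $\langle2\rho,\nu_b\rangle\geq r+1$.
\end{lemma}

\begin{proof}
The component of $b$ in some $G_i$ is nonbasic, and $\mu$ is nontrivial on this $G_i$. We may replace $G$ with $G_i$. According to He (2014, 3.7; 2016, 3.3), the class $b$ is represented by an element $w$ of the Iwahori--Weyl group of $G_B$ whose length is $\langle2\rho,\nu_b\rangle$. Write $w=u\tau$ with $u$ in the affine Weyl group and $\tau$ of length zero. By (\ref{newton}a), $\tau$ represents the basic class, and so $J_i$ is the form of $G$ with Frobenius $\tau\sigma$. Its $\Q_p$-rank is the dimension of the set of fixed points of $\tau\sigma$ in the base alcove, which is one less than the number of orbits of $\tau\sigma$ on the set of simple affine reflections.

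Suppose that $w$ has length $\leq r$. Then a reduced expression for $u$ omits one of the orbits. Because $G$ is simple, this orbit meets every connected component of the affine Dynkin diagram. The remaining simple reflections therefore fix a face of the alcove, and this face is stable under $\tau\sigma$. Its barycentre is fixed by $w\sigma$. Hence $\nu_b=0$, contrary to hypothesis.
\end{proof}

\begin{example}\label{examples}
Counting orbits gives the following values.
\[
\begin{array}{ll}
\GSp_{2g} & r=\lfloor g/2\rfloor\\
\mathrm{GU}(a,b)\text{ over }\Q,\ \text{split at }p & r=\gcd(a,b)-1\\
\mathrm{GU}(1,n-1)\text{ over }\Q,\ \text{unramified at an inert }p & r=\lfloor(n-1)/2\rfloor\\
\text{Hilbert modular, }p\text{ inert in a field of even degree} & r=1\\
E_7\text{ over }\Q,\ \text{split at }p & r=4.
\end{array}
\]
\end{example}

\subsection{Its specializations}

By a \emph{system of coordinates} on $\Fl$, we mean a family $e=(e_0,\dots,e_M)$ of sections of some $\OO(m)$, $m\geq1$, without common zero. It defines a morphism $\Fl\to\PP^M$, and hence a map $\spe_e\colon|\Fl|\to\PP^M_\F$. Let $Z_e$ be the Zariski closure of $\spe_e(Z)$.

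\begin{proposition}\label{dim}
For every system of coordinates, $\dim Z_e\leq d-r-1$.
\end{proposition}

(When $r=d$, this means that $Z_e$ is empty.)

\begin{proof}
The map $\spe_e$ is spectral and $Z$ is closed, and so $\spe_e(Z)$ is pro-constructible. It therefore contains the generic points of its closure. Let $\spe_e(z)$, $z\in Z$, be such a generic point, and let $s$ be its transcendence degree over $\F$.

Let $H$ be the completed residue field at $z$, and let $\tilde H$ be the residue field of its valuation of rank one. The point $z$ is given by a valuation ring of $\tilde H$, whose residue field contains that of $\spe_e(z)$. Hence $\tilde H$ has transcendence degree at least $s$ over $\F$, and so it has a chain of valuation rings of length $s$ containing $\F$. Because $\Fl$ is proper, these define a chain of specializations of length $s$ in $\Fl$. Its members have the same generalization of rank one as $z$, and so they lie in a single nonbasic stratum. Now apply (\ref{newton}c) and Lemma \ref{rank}.
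\end{proof}

\begin{lemma}\label{separate}
Let $N$ be a quasi-compact open subset of $\Fl$ disjoint from $Z$. There exists a system of coordinates $e$ such that $\spe_e(N)$ is disjoint from $Z_e$.
\end{lemma}

\begin{proof}
The set $N$ is defined over some $k$. Start with the model of $\Fl$ given by a projective embedding by $\OO(1)$. By Raynaud's theorem (Bosch and L\"utkebohmert 1993, 4.4), after a blow-up with centre in the special fibre, $N$ is the inverse image of an open subset of the special fibre. The blow-up carries a very ample line bundle with generic fibre $\OO(m)$ for some $m$. Let $e$ be a basis for its sections. Then $N=\spe_e^{-1}(O)$ for an open subset $O$ of $\PP^M_\F$, and $Z_e$ lies in the complement of $O$.
\end{proof}

\section{Contraction of the nonbasic locus}

\subsection{Construction of the model}

\begin{theorem}\label{contract}
Let $Q$ be a quasi-compact open subset of $U_K$. There exist a level $K'$, a normal model $\XX$ of $\Sh^*_{K'}$, and a closed subset $T$ of $\XX_\F$ of dimension $\leq d-r-1$ such that
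\[
Q_{K'}\subset\spe^{-1}(\XX_\F\smallsetminus T)\subset U_{K'}.
\]
Here $Q_{K'}$ is the inverse image of $Q$.
\end{theorem}

\begin{proof}
The inverse image of $Q$ in $\bar S_\infty$ is quasi-compact, and so $\pi$ maps it into a quasi-compact open set $N$ disjoint from $Z$. Choose $e$ as in Lemma \ref{separate}, and let $f_\alpha=\pi^*e_\alpha$. By (\ref{HT}a), the $f_\alpha$ are sections of $\omega^m\otimes\widehat\OO$ without common zero.

\emph{Step 1: approximation.} Every point of $\bar S_\infty$ has a neighbourhood on which, for some $\beta$, we have $|f_\alpha|\leq|f_\beta|$ for all $\alpha$, and on which $|f_\beta|$ is bounded below relative to a local generator of $\omega^m$. Apply Lemma \ref{approx} and the quasi-compactness of $\bar S_\infty$. We obtain a level $K'$, a finite covering of $\bar S_{K'}$ by affinoids $V$, and for each $V$ an index $\beta(V)$ and sections $f^V_\alpha\in H^0(V,\omega^m)$, such that
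\begin{equation}\label{ineq}
|f_\alpha|\leq|f_{\beta(V)}|,\qquad|f_\alpha-f^V_\alpha|\leq|p|\cdot|f_{\beta(V)}|\qquad\text{(all }\alpha)
\end{equation}
at all points above $V$. After a small perturbation, we may suppose that the $V$ and the $f^V_\alpha$ are defined over $k$.

\emph{Step 2: a model of the toroidal compactification.} By Raynaud's theorem, there is a model $\YY$ of $\bar S_{K'}$ such that each $V$ is the inverse image of an open subset of $\YY_\F$. We may suppose that $\YY$ is normal. Then an analytic function of absolute value $\leq1$ on the generic fibre of a formal open subset of $\YY$ is regular on that subset.

By (\ref{ineq}), the section $f^V_{\beta(V)}$ has no zero on $V$, and the ratio of two of these sections has absolute value $1$ wherever both are defined. They are therefore local generators of a line bundle $\LL$ on the formal completion of $\YY$. By Grothendieck's existence theorem, $\LL$ is a line bundle on $\YY$, and its generic fibre is $\omega^m$. Again by (\ref{ineq}), the $f^V_\alpha$ are local sections of $\LL$, and for a fixed $\alpha$ they agree modulo $p$ on the overlaps. Thus they patch to global sections of $\LL|\YY_\F$, which generate it. We obtain a morphism
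\[
\bar\pi\colon\YY_\F\to\PP^M_\F,\qquad\bar\pi^*\OO_{\PP^M}(1)\simeq\LL|\YY_\F,
\]
and (\ref{ineq}) shows that
\begin{equation}\label{square}
\bar\pi(\spe(x))=\spe_e(\pi(x))\qquad\text{for all }x\in|\bar S_\infty|.
\end{equation}

\emph{Step 3: contraction.} A line bundle on a scheme proper over an excellent base is semiample if it is semiample on the part of characteristic zero and on each fibre of positive characteristic (Witaszek 2021, Theorem 1.2). The bundle $\LL$ is semiample on the generic fibre, where it equals $\omega^m$, and it is generated by its sections on the special fibre. Hence it is semiample. Let
\[
q\colon\YY\to\XX=\Proj\bigoplus\nolimits_{n\geq0}H^0(\YY,\LL^n)
\]
be the associated morphism. Then $\XX$ is a normal model of $\Sh^*_{K'}$, the fibres of $q$ are connected, and a power of $\LL$ is the inverse image of an ample line bundle on $\XX$. Put
\[
T=q(\bar\pi^{-1}(Z_e)).
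\]

Let $D$ be an irreducible closed subset of $\YY_\F$. Both $\dim q(D)$ and $\dim\bar\pi(D)$ equal the Iitaka dimension of $\LL|D$. Therefore $\dim T\leq\dim Z_e\leq d-r-1$ by Proposition \ref{dim}. The same remark shows that $\bar\pi$ is constant on the fibre of $q$ over each closed point, as this fibre is connected. Hence $q^{-1}(T)=\bar\pi^{-1}(Z_e)$.

Now let $x\in|\bar S_\infty|$. By (\ref{square}), the image of $x$ in $\Sh^*_{K'}$ specializes into $T$ if and only if $\spe_e(\pi(x))\in Z_e$. This fails if $x$ lies over $Q$, by the choice of $e$. It holds if $\pi(x)\in Z$, which is so for every $x$ not lying over $U_{K'}$, including the points of the boundary (Proposition \ref{boundary}).
\end{proof}

\subsection{Complete intersections in the basic locus}

\begin{theorem}\label{ci}
Let $\Sigma$ be a finite, possibly empty, subset of $U_K(C)$. There exist a level $K'$, a finite morphism $\varphi\colon\Sh^*_{K'}\to\PP^d_C$, and a linear subspace $\Lambda$ of $\PP^d_C$ of dimension $r$, such that $\varphi^{-1}(\Lambda)$ is contained in $U_{K'}$ and contains the inverse image of $\Sigma$.
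\end{theorem}

\begin{proof}
Apply Theorem \ref{contract} with a $Q$ containing $\Sigma$, and let $\mathfrak{A}$ be an ample line bundle on $\XX$. Let $\Sigma'$ be the inverse image of $\Sigma$. Then $\spe(\Sigma')$ is a finite set of closed points disjoint from $T$.

Choose successively sections $\bar g_1,\dots,\bar g_{d+1}$ of powers of $\mathfrak{A}$ on $\XX_\F$ as follows. Let $D_i$ be the set of common zeros of $\bar g_1,\dots,\bar g_i$. We require that $\bar g_i$ vanish identically on no positive-dimensional irreducible component of $D_{i-1}$, and on no irreducible component of $T\cap D_{i-1}$. None of these components is contained in $\spe(\Sigma')$, and so for $i\leq d-r$ we can also require that $\bar g_i$ vanish on $\spe(\Sigma')$. Finally, we take $\bar g_{d+1}$ to have no zero on the finite set $D_d$. Then
\[
D_{d+1}=\emptyset,\qquad T\cap D_{d-r}=\emptyset .
\]
After replacing the $\bar g_i$ with powers, we may suppose that they lift to sections $g_i$ on $\XX$ of a single power $\mathfrak{A}^n$, and that $\mathfrak{A}^n$ has a section $h$ with no zero on $\spe(\Sigma')$.

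If $\Sigma'$ is not empty, we correct the lifts. For $i\leq d-r$ and $u\in\Sigma'$, the number $\varepsilon_{i,u}=g_i(u)/h(u)$ lies in the maximal ideal of $\OO_C$. Replace $g_i$ with $\prod_{u\in\Sigma'}(g_i-\varepsilon_{i,u}h)$ if $i\leq d-r$, and with $g_i^{|\Sigma'|}$ otherwise. This does not change the zeros on the special fibre, and now $g_1,\dots,g_{d-r}$ vanish on $\Sigma'$.

The $g_i$ have no common zero, and so they define a morphism $\varphi$ to $\PP^d_C$, which is finite because $\mathfrak{A}$ is ample. Let $\Lambda$ be the subspace on which the first $d-r$ coordinates vanish. Every point of $\varphi^{-1}(\Lambda)$ specializes into $D_{d-r}$, hence not into $T$, and so it lies in $U_{K'}$.
\end{proof}

\begin{corollary}\label{meets}
Every nonempty closed subvariety of $\Sh_K$ of codimension $\leq r$ meets $U_K$; in particular, every connected component does. The boundary of $\Sh^*_K$ has codimension $\geq r+1$.
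\end{corollary}

\begin{proof}
If $D$ is a closed subvariety of $\Sh^*_{K'}$ of dimension $\geq d-r$, then $\varphi(D)$ meets $\Lambda$, and so $D$ meets $\varphi^{-1}(\Lambda)$.
\end{proof}

\section{Automorphic functions on the basic locus}

\subsection{Meromorphic functions near a complete intersection}

For a closed subset $Y$ of an irreducible variety $P$, let $K(P_{/Y})$ denote the ring of formal rational functions on the completion of $P$ along $Y$. We use two theorems of Hironaka and Matsumura (1968, 3.3 and 2.7).
\begin{itemize}
\item If $Y\subset\PP^d$ is connected and of positive dimension, then $K(\PP^d_{/Y})$ is the function field $K(\PP^d)$.
\item If $P'\to P$ is a proper surjective morphism of irreducible varieties and $Y'$ is the inverse image of $Y$, then $K(P'_{/Y'})$ is the total ring of fractions of $K(P')\otimes_{K(P)}K(P_{/Y})$.
\end{itemize}

\begin{lemma}\label{G3}
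Let $P$ be an irreducible projective variety of dimension $d$ over $C$, let $\varphi\colon P\to\PP^d$ be finite, and let $Y$ be the inverse image of a linear subspace of positive dimension. Then $Y$ is connected. If $U$ is a connected smooth open subspace of the adic space of $P$ containing $Y$, then every meromorphic function on $U$ is rational.
\end{lemma}

\begin{proof}
The two theorems show that $K(P_{/Y})=K(P)$. As this is a field, $Y$ is connected.

Let $f$ be meromorphic on $U$. Because $U$ is smooth, the poles of $f$ form a Cartier divisor, and so $f=s_1/s_0$ with $s_0\neq0$ and $s_1$ sections of a line bundle on $U$. Restrict the line bundle and the two sections to the infinitesimal neighbourhoods of $Y$. These are projective, and so by rigid analytic GAGA we obtain a line bundle and two sections on the formal scheme $P_{/Y}$. At a closed point of $Y$, the completed local rings of $U$ and of $P_{/Y}$ coincide. Hence $s_0$ is not a zero divisor on $P_{/Y}$, and $s_1/s_0$ is an element of $K(P_{/Y})$, that is, a rational function $f'$. The functions $f$ and $f'$ have the same expansion at a point of $Y$, and so they agree on the connected space $U$.
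\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $(G,X)$ be a Shimura datum and $p$ a prime for which $r\geq1$.
\begin{enumerate}
\item[(a)] The intersection of $U_K$ with each connected component of $\Sh_K$ is nonempty and connected.
\item[(b)] Every meromorphic function on $U_K$ is the restriction of a unique rational function on $\Sh_K$.
\item[(c)] For every algebraic vector bundle $E$ on $\Sh_K$, restriction is a bijection from the algebraic sections of $E$ on $\Sh_K$ to its analytic sections on $U_K$.
\item[(d)] There is a canonical isomorphism $\Sh^*_K\simeq\Proj\bigoplus_{n\geq0}H^0(U_K,(\Omega^d)^{\otimes n})$.
\end{enumerate}
\end{theorem}

\begin{proof}
(a) It is nonempty by Corollary \ref{meets}. Let $u_1,u_2\in U_K(C)$ lie on the same component of $\Sh_K$, and apply Theorem \ref{ci} with $\Sigma=\{u_1,u_2\}$. Let $P$ be a connected component of $\Sh^*_{K'}$ above this component. It is normal, hence irreducible. By Lemma \ref{G3}, $P\cap\varphi^{-1}(\Lambda)$ is connected. Its image in $U_K$ contains $u_1$ and $u_2$.

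(b) Let $f$ be meromorphic on $U_K$, and choose $K'$ and $\varphi$ as in Theorem \ref{ci}. By (a), applied at the level $K'$, and Lemma \ref{G3}, the inverse image of $f$ is the restriction of a unique rational function on $\Sh_{K'}$. By uniqueness this function is invariant under $K/K'$, and so it descends to $\Sh_K$.

(c) Let $s$ be a section on $U_K$. On applying (b) to its coordinates in a rational trivialization of $E$, we find that $s$ is the restriction of a unique rational section. This has no pole along any divisor that meets $U_K$. As $r\geq 1$, every divisor meets $U_K$ (Corollary \ref{meets}), and so the section is regular.

(d) The variety $\Sh^*_K$ is normal, and its boundary has codimension $\geq2$ (Corollary \ref{meets}). Therefore (c) identifies $H^0(U_K,(\Omega^d)^{\otimes n})$ with the space of sections of the $n$th power of an ample line bundle on $\Sh_K^*$.
\end{proof}

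\subsection{Higher cohomology}

\begin{theorem}\label{coh}
Assume that $\Sh_K$ is compact, and regard $\Sh_K$ and $U_K$ as spaces over $k$. For every vector bundle $E$ on $\Sh_K$, the map
\[
H^i(\Sh_K,E)\to H^i(U_K,E)
\]
is bijective for $i<r$ and injective for $i=r$.
\end{theorem}

\begin{proof}
Let $K'$, $\XX$, $T$ be as in Theorem \ref{contract}, and let $U'=\spe^{-1}(\XX_\F\smallsetminus T)$. We first prove the statement for the pair $U'\subset\Sh_{K'}$, over the field of definition of $\XX$.

Extend $E$ to a coherent sheaf $\mathfrak{E}$ on $\XX$, and let $A=R\Gamma_T(\XX,\mathfrak{E})$. Let $\mathfrak{D}$ be a dualizing complex on $\XX$, normalized so that on the generic fibre it is a line bundle in degree $0$. As $T$ has codimension $\geq r+2$ in $\XX$, the local cohomology sheaves of $\mathfrak{D}$ along $T$ vanish in degrees $\leq r+1$. Now $\mathfrak{E}\simeq R\mathcal{H}om(\mathfrak{E}',\mathfrak{D})$, where $\mathfrak{E}'=R\mathcal{H}om(\mathfrak{E},\mathfrak{D})$, and the cohomology sheaves of $\mathfrak{E}'$ in nonzero degrees are killed by a power of $p$. Hence $H^i(A)$ is killed by a power of $p$ for $i\leq r+1$. It follows that the derived $p$-adic completion $\hat A$ has $H^i(\hat A)[1/p]=0$ for $i\leq r$. On completing the triangle
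\[
A\to R\Gamma(\XX,\mathfrak{E})\to R\Gamma(\XX\smallsetminus T,\mathfrak{E})
\]
and inverting $p$, we obtain a triangle $\hat A[1/p]\to R\Gamma(\Sh_{K'},E)\to R\Gamma(U',E)$, which gives the statement for $U'$.

Now exhaust $U_K$ by quasi-compact open sets $Q_1\subset Q_2\subset\cdots$. Given $j$, choose $U'$ to contain the inverse image of $Q_j$. Being quasi-compact, $U'$ lies over some $Q_l$. For $i\leq r$, the composite $H^i(\Sh_K,E)\to H^i(Q_l,E)\to H^i(U',E)$ is injective, and so the first map is. For $i<r$, the inverse image on $U'$ of a class on $Q_l$ extends to $\Sh_{K'}$; on taking the trace, we see that the restriction of the class to $Q_j$ extends to $\Sh_K$. Thus, for $i<r$, the inverse system $(H^i(Q_j,E))_j$ is pro-isomorphic to the constant system $H^i(\Sh_K,E)$. The theorem follows on passing to the limit.
\end{proof}

\section{The scheme $L$}

In this section $p$ is odd and $(G,X)$ is a Shimura $p$-datum of Hodge type. Thus $G$ is a reductive group over $\Z_{(p)}$, embedded compatibly with $X$ in the group $\GSp(V)$ of a self-dual symplectic lattice. We take $K_p=G(\Z_p)$, and $K^p$ sufficiently small.

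\subsection{Uniformization of the basic locus}

\begin{plain}\label{models}
Let $\cS_K$ be the canonical integral model over $W$. It is smooth, and finite over a Siegel moduli scheme (Kisin 2010). Let $\lambda$ be the Hodge line bundle. We use the following results.
\begin{enumerate}
\item[(a)] The scheme $\cS_K$ is open and dense in a normal flat projective $W$-scheme $\cS^*_K$ with generic fibre $\Sh_K^*$. The boundary is the closure of its generic fibre, and a power of $\lambda$ extends to an ample line bundle on $\cS_K^*$. Each connected component of $\cS_K$ has a connected special fibre (Madapusi Pera 2019, 4.1.11, 5.2.11).
\item[(b)] Let $\RZ$ be the basic Rapoport--Zink formal scheme, and let $I$ be the inner form of $G$ attached to the basic isogeny class. Thus $I(\mathbb{R})$ is compact modulo its centre, $I_{\Q_p}=J$, and $I(\A_f^p)=G(\A_f^p)$. The formal scheme
\[
\MM_K=I(\Q)\backslash\RZ\times G(\A_f^p)/K^p
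\]
is the completion of $\cS_K$ along the basic stratum of its special fibre. This identification is compatible with the actions of $G(\A_f^p)$, with the Weil descent data, and with morphisms of Shimura $p$-data that preserve the basic class (Kim 2018; Howard and Pappas 2017, 3.3.2).
\end{enumerate}
On $\RZ$, the bundle $\lambda$ is the determinant of the cotangent space of the universal $p$-divisible group.
\end{plain}

\begin{lemma}\label{tube}
The space $U_K$ is contained in the generic fibre of $\MM_K$, and the two have the same points over $\Q_p^{\mathrm{al}}$.
\end{lemma}

\begin{proof}
Let $x$ be a point of $\Sh_K$ over a finite extension of $\Q_p$, chosen so large that the abelian variety $A_x$ is semistable. The Galois representation at $x$ takes values in $G(\Q_p)$, and Fontaine's functor $D_{\mathrm{st}}$ attaches to it a $(\varphi,N)$-module with $G$-structure. The bundle $\ad\mathcal{E}_{\pi(x)}$ is the one attached to $D_{\mathrm{st}}(\g)$, and its slopes are, up to sign, those of $\varphi$ (Fargues and Fontaine 2018, \S\S10.3, 10.6). Therefore $x\in U_K$ if and only if the Newton cocharacter is central.

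Suppose that it is. The operator $N$ is an element of $D_{\mathrm{st}}(\operatorname{Lie}G)$ satisfying $\varphi(N)=p^{-1}N$, and this isocrystal has slope zero. Hence $N=0$, and $A_x$ has good reduction (Coleman and Iovita 1999). Thus $x$ extends to a point of $\cS_K$, whose reduction is basic. Conversely, a point with basic reduction has a central Newton cocharacter. This proves the second assertion.

Let $Q$ be a quasi-compact open subset of $U_K$. The points of $Q$ that do not specialize to a basic point of $\cS_K$ form a constructible set with no point over $\Q_p^{\mathrm{al}}$, and such a set is empty. Hence $U_K$ lies in the interior of the inverse image of the basic stratum, which is the generic fibre of $\MM_K$.
\end{proof}

\subsection{Construction of $L$ when $r\geq1$}

Let
\[
R_{K,n}=H^0(\MM_K,\lambda^n)=\{I(\Q)\text{-equivariant maps }G(\A_f^p)/K^p\to H^0(\RZ,\lambda^n)\},
\]
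and define
\[
L^*_K=\Proj\bigoplus\nolimits_{n\geq0}R_{K,n}.
\]
Let $L_K$ be the set of points of $L_K^*$ over which the tower obtained by shrinking $K^p$ is \'etale. These definitions use only $\RZ$, with its line bundle, and the groups $I(\Q)$ and $G(\A_f^p)$.

\begin{theorem}\label{L}
Assume that $r\geq1$. For every vector bundle $E$ on $\cS_K$,
\[
H^0(\cS_K,E)\simeq H^0(\MM_K,E).
\]
There are canonical isomorphisms $L^*_K\simeq\cS^*_K$ and $L_K\simeq\cS_K$, compatible with the actions of $G(\A_f^p)$ and with the Weil descent data.
\end{theorem}

\begin{proof}
By Corollary \ref{meets}, Lemma \ref{tube}, and (\ref{models}a), the basic stratum meets every connected component of $\cS_K$ and of its special fibre. As both are smooth, a section on either of them that vanishes on the completion along the basic stratum is zero.

Let $s\in H^0(\MM_K,E)$. By Lemma \ref{tube}, it defines a section on $U_K$, and by Theorem \ref{main}(c) this comes from a unique algebraic section $s'$ over $C$. By uniqueness, $s'$ is fixed by the Galois group of $B$, and so it is defined over $B$. Let $a\geq0$ be the smallest integer such that $p^as'$ extends to $\cS_K$. The restriction of this extension to $\MM_K$ agrees with $p^as$ at all $\Q_p^{\mathrm{al}}$-points of the generic fibre, and so it equals $p^as$. If $a>0$, then the reduction of $p^as'$ modulo $p$ is a nonzero section that vanishes on the completion along the basic stratum, which is impossible. Hence $a=0$. This proves the first assertion.

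By (\ref{models}a) and Corollary \ref{meets}, the boundary of the normal scheme $\cS^*_K$ has codimension $\geq2$. Therefore $R_{K,n}=H^0(\cS^*_K,\lambda^n)$ for all sufficiently divisible $n$, and so $L^*_K\simeq\cS^*_K$. The compatibilities follow from (\ref{models}b).

The tower is \'etale over $\cS_K$. Conversely, suppose that it is \'etale over a point $x$ of $\cS_K^*$. Choose a strictly henselian discrete valuation ring and a map from its spectrum to $\cS^*_K$ that sends the closed point to $x$ and the generic point into $\cS_K$. The tower splits over this ring, and so the $\ell$-adic Tate modules ($\ell\neq p$) of the abelian variety at the generic point are unramified. By the criterion of N\'eron, Ogg, and Shafarevich, the abelian variety has good reduction. As $\cS_K$ is finite over the Siegel moduli scheme and $\cS_K^*$ is separated, $x\in\cS_K$.
\end{proof}

\subsection{Construction of $L$ in general}

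When $r=0$, we enlarge the group. Endow $\Z_{(p)}^3$ with the form $x^2+y^2+z^2$, so that $V\otimes\Z_{(p)}^3$ is again a self-dual symplectic lattice. Let $H$ be the centralizer in $\GSp(V\otimes\Z_{(p)}^3)$ of the connected centre of $G$. It is a reductive group over $\Z_{(p)}$ containing $G$. Let $G^\sharp$ be the identity component of the kernel of the projection of $H$ onto the product of those $\Q$-simple factors of $H^{\mathrm{ad}}$ on which the elements of $X$ are trivial. As $G^{\mathrm{ad}}$ has no such factor, $G\subset G^\sharp$. We obtain an embedding $(G,X)\to(G^\sharp,X^\sharp)$ of Shimura $p$-data of Hodge type. It preserves the basic class, because the connected centre of $G$ is central in $G^\sharp$. Choose $K^\sharp$ so that $\Sh_K\to\Sh_{K^\sharp}$ is a closed immersion (Kisin 2010, 2.1.2).

\begin{proposition}\label{rzero}
The datum $(G^\sharp,X^\sharp)$ has $r\geq1$, and $\cS_K$ is the normalization of the smallest closed subscheme of $L_{K^\sharp}$ through which $\MM_K\to\MM_{K^\sharp}\to L_{K^\sharp}$ factors.
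\end{proposition}

\begin{proof}
The group $\mathrm{SO}_3$ of the ternary form lies in $H$ and commutes with $G$. It therefore embeds into the inner form of $H_{\Q_p}$ attached to the basic class. Over an algebraically closed field, each almost-simple factor of $H$ is the special linear or the symplectic group of a space $V_\chi\otimes\Z_{(p)}^3$, where $V_\chi$ is a weight space for the connected centre of $G$, and $\mathrm{SO}_3$ does not act on such a space by scalars. Thus $\mathrm{SO}_3$ maps nontrivially to every simple adjoint factor of the inner form. It is split over $\Q_p$ because $p$ is odd, and so all these factors are isotropic.

Theorem \ref{L} now identifies $L_{K^\sharp}$ with $\cS_{K^\sharp}$. The morphism $\cS_K\to\cS_{K^\sharp}$ is finite, and a closed immersion on the generic fibres, and so $\cS_K$ is the normalization of its image. Since the basic stratum meets every component of $\cS_K$, this image is the smallest closed subscheme through which $\MM_K$ factors.
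\end{proof}

When $r=0$, we take this normalization as the definition of $L_K$. In all cases, $L=\varprojlim_{K^p}(L_K)_\F$ is then an $\F$-scheme, constructed from Rapoport--Zink spaces and the groups acting on them, that is equivariantly isomorphic to the reduction of the Shimura variety.

\subsection{Complements}

\paragraph{The number $r$ cannot be increased in general.}
In the situation of this section, the closure in $\cS^*_K$ of a projective subvariety of $U_K$ has its special fibre in the basic stratum. The dimension of the subvariety is therefore at most that of the basic stratum. For $\mathrm{GU}(1,n-1)$ at an inert prime, the latter is $\lfloor(n-1)/2\rfloor$ (Vollaard and Wedhorn 2011), which equals $r$ (Example \ref{examples}).

\paragraph{General Shimura varieties.}
The right-hand side of Theorem \ref{main}(d) depends only on the analytic space $U_K$. Hence, when $r\geq1$, any description of $U_K$ as a quotient of a local Shimura variety is automatically a description of $\Sh^*_K$ and of its field of functions. This applies at ramified primes, at all levels at $p$, and to Shimura varieties that have no known interpretation as moduli varieties.

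\section*{References}
\begingroup\small\parindent=0pt\parskip=3pt

Andreotti, A. and Grauert, H. 1961. Algebraische K\"orper von automorphen Funktionen. \emph{Nachr. Akad. Wiss. G\"ottingen}, 39--48.

Bosch, S. and L\"utkebohmert, W. 1993. Formal and rigid geometry I. \emph{Math. Ann.} 295.

Boxer, G. 2015. \emph{Torsion in the coherent cohomology of Shimura varieties and Galois representations}. Thesis, Harvard University.

Caraiani, A. and Scholze, P. 2017. On the generic part of the cohomology of compact unitary Shimura varieties. \emph{Ann. of Math.} 186.

Chen, M., Fargues, L., and Shen, X. 2021. On the structure of some $p$-adic period domains. \emph{Camb. J. Math.} 9.

Cherednik, I. V. 1976. Uniformization of algebraic curves by discrete arithmetic subgroups of $\mathrm{PGL}_2(k_w)$ with compact quotients. \emph{Mat. Sb.} 100.

Coleman, R. and Iovita, A. 1999. The Frobenius and monodromy operators for curves and abelian varieties. \emph{Duke Math. J.} 97.

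Diao, H., Lan, K.-W., Liu, R., and Zhu, X. 2023. Logarithmic Riemann--Hilbert correspondences for rigid varieties. \emph{J. Amer. Math. Soc.} 36.

Drinfeld, V. G. 1976. Coverings of $p$-adic symmetric domains. \emph{Funct. Anal. Appl.} 10.

Fargues, L. and Fontaine, J.-M. 2018. Courbes et fibr\'es vectoriels en th\'eorie de Hodge $p$-adique. \emph{Ast\'erisque} 406.

Ghitza, A. 2004. Hecke eigenvalues of Siegel modular forms (mod $p$) and of algebraic modular forms. \emph{J. Number Theory} 106.

Gleason, I. and Louren\c{c}o, J. 2022. On the connectedness of $p$-adic period domains. Preprint.

Goldring, W. and Koskivirta, J.-S. 2019. Strata Hasse invariants, Hecke algebras and Galois representations. \emph{Invent. Math.} 217.

He, X. 2014. Geometric and homological properties of affine Deligne--Lusztig varieties. \emph{Ann. of Math.} 179.

He, X. 2016. Kottwitz--Rapoport conjecture on unions of affine Deligne--Lusztig varieties. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 49.

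Hironaka, H. and Matsumura, H. 1968. Formal functions and formal embeddings. \emph{J. Math. Soc. Japan} 20.

Howard, B. and Pappas, G. 2017. Rapoport--Zink spaces for spinor groups. \emph{Compos. Math.} 153.

Kim, W. 2018. Rapoport--Zink spaces of Hodge type; Rapoport--Zink uniformization of Hodge-type Shimura varieties. \emph{Forum Math. Sigma} 6.

Kisin, M. 2010. Integral models for Shimura varieties of abelian type. \emph{J. Amer. Math. Soc.} 23.

Kisin, M. 2017. Mod $p$ points on Shimura varieties of abelian type. \emph{J. Amer. Math. Soc.} 30.

Langlands, R. P. and Rapoport, M. 1987. Shimuravariet\"aten und Gerben. \emph{J. Reine Angew. Math.} 378.

Madapusi Pera, K. 2019. Toroidal compactifications of integral models of Shimura varieties of Hodge type. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 52.

Milne, J. S. 2009. Points on Shimura varieties over finite fields: the conjecture of Langlands and Rapoport. Version 4.00; first posted on arXiv in 2007.

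Milne, J. S. 2026. On the Hodge, Tate, and standard conjectures for abelian varieties. arXiv:2612.32557.

Mumford, D. 1977. Hirzebruch's proportionality theorem in the non-compact case. \emph{Invent. Math.} 42.

Rapoport, M. and Zink, T. 1996. \emph{Period spaces for $p$-divisible groups}. Ann. of Math. Studies 141.

Rodr\'iguez Camargo, J. E. 2022. Locally analytic completed cohomology. arXiv:2209.01057.

Scholze, P. 2015. On torsion in the cohomology of locally symmetric varieties. \emph{Ann. of Math.} 182.

Serre, J.-P. 1996. Two letters on quaternions and modular forms (mod $p$). \emph{Israel J. Math.} 95.

Shen, X. 2023. Harder--Narasimhan strata and $p$-adic period domains. \emph{Trans. Amer. Math. Soc.} 376; arXiv:1909.02230.

Shen, X. and Wu, P. 2026. On $p$-adic uniformization of Shimura varieties. arXiv:2611.40550.

Varshavsky, Y. 1998. $p$-adic uniformization of unitary Shimura varieties. \emph{Publ. Math. IH\'ES} 87.

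Vollaard, I. and Wedhorn, T. 2011. The supersingular locus of the Shimura variety of $\mathrm{GU}(1,n-1)$ II. \emph{Invent. Math.} 184.

Witaszek, J. 2021. Relative semiampleness in mixed characteristic. arXiv:2106.06088.

\endgroup
\end{document}
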